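\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[left=3.2cm,right=3.2cm,top=2.6cm,bottom=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\adj}{adj}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
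\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Xreg}{X_{\mathrm{reg}}}
\newcommand{\Xhat}{\widehat{X}}

\title{Poincaré inequalities on complex analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponents for which complex analytic varieties, with arbitrary singularities and in any codimension, satisfy a Poincaré inequality on the balls of their inner metric. The inequality holds for every $p>2$, with constants that depend on the variety only through its dimension and a bound on its volume, and it can fail for $p=2$. The constant grows like $(p-2)^{-1/2}$, and this rate is sharp. It follows that an irreducible affine or projective variety of dimension at least two is a Loewner space, and that $p$-harmonic functions on it satisfy a Harnack inequality for $p>2$. For projective varieties we prove a global inequality whose constant is linear in the degree. We deduce that a connected projective manifold of degree $D$ with Ricci curvature at least $-K$, $K\geq2$, has first eigenvalue at least $c/(D^2\log(DK))$, where $c$ depends only on the dimension, and we show that this bound is optimal. We also extend the logarithmic lower bound of Dai, Yoshikawa and Cao for the first eigenvalue of a degenerating family to bases of any dimension.
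\end{abstract}

\tableofcontents

\section*{Introduction}
{\let\thefootnote\relax\footnotetext{\textit{2020 Mathematics Subject Classification.} Primary 32C25, 46E36; Secondary 32S05, 58J50, 30L10, 53A10.\\ \textit{Key words and phrases.} Poincaré inequality, inner metric, branched covering, Loewner space, $p$-harmonic function, first eigenvalue, degeneration.}}

Let $X$ be a complex analytic subset of pure dimension $n\geq1$ of an open set in $\C^N$. Its regular part $\Xreg$ is a minimal submanifold, and much of the analysis on $X$ is insensitive to the singularities for this reason. The volume of balls is controlled by Lelong's monotonicity formula, the Sobolev inequality holds by Michael and Simon \cite{MS}, and Li and Tian \cite{LT} bound the heat kernel of a projective variety from above. The Poincaré inequality is of a different nature. It bounds the oscillation of a function by its gradient, so it measures how well $X$ is connected. Bombieri and Giusti \cite{BG} proved it for area-minimizing boundaries, which have real codimension one. Complex varieties minimize area too, but their theorem fails already for the conics $xy=\varepsilon$, which consist of two large sheets joined by a thin neck. This leaves the problem of deciding which Poincaré inequalities, if any, hold on all complex varieties, and on what their constants depend. We solve this problem here.

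\textbf{The local inequality.} Denote by $\mu$ the $2n$-dimensional volume on $X$ and by $d$ the Riemannian distance of $\Xreg$, which we call the inner metric. We write $B(x,r)\subset\Xreg$ for inner balls and $\BB(x,r)\subset\C^N$ for Euclidean balls. The mean of a function $u$ over a set $B$ is denoted by $u_B$ or by $\fint_Bu$.

\begin{theoremA}
For every $n\geq1$ and $\Theta\geq1$ there exist constants $C$ and $\Lambda$, depending only on $n$ and $\Theta$, with the following property. Suppose $X$ is a closed analytic subset of pure dimension $n$ of a ball $\BB(x,R)\subset\C^N$, with $x\in\Xreg$ and $\mu(X)\leq\Theta R^{2n}$. Then for all $0<r\leq R/\Lambda$, $2<p\leq3$ and $u\in C^1(B(x,\Lambda r))$ with $|\nabla u|\in L^p$,
\[
\Big(\fint_{B(x,r)}|u-u_{B(x,r)}|^p\,d\mu\Big)^{1/p}\leq\frac{C\,r}{\sqrt{p-2}}\Big(\fint_{B(x,\Lambda r)}|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
\end{theoremA}

Theorem~A is proved as Theorem~\ref{Th_Local}. Nothing is assumed about the singularities, and the constants do not depend on the codimension. The factor $(p-2)^{-1/2}$ cannot be improved (Example~\ref{Ex_Quadric}). The threshold is $2$ in every dimension. This is a complex phenomenon, which does not hold for minimal submanifolds in general (Remark~\ref{Rmq_Hypotheses}).

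The inequalities known in higher codimension are of other kinds. Some allow several constants in place of the single constant $u_B$, as in the work of De Lellis and Spadaro on multivalued functions \cite{DS} and of Menne on varifolds \cite{Men}. Others require an indecomposability property, as in the work of Ding, Jost and Xin \cite{DJX}. For a fixed singular set, Valette and Valette \cite{VV} prove a global inequality on bounded connected subanalytic domains. Near an isolated subanalytic singularity, Mosca \cite{Mos} derives Harnack inequalities from a doubling and Poincaré condition on inner balls. The closest result that we know of is \cite[Proposition~6.2]{Harm}. It is a Poincaré inequality with a logarithmic loss, for bounded functions on annuli around an isolated complex singularity, with constants depending on the germ. Its proof uses linear projections, as does ours.

Our proof treats $X$ as a branched covering of a ball in $\C^n$ and $u$ as a multivalued function on that ball. Since $p>2$, Morrey's inequality bounds the oscillation of the ordered values of $u$ on most complex lines through a given point. Suppose that these values have a large gap. Then the sheets on the two sides of the gap are never exchanged along those lines, so the symmetric functions of the lower sheets are holomorphic on them. A theorem of Hartogs and Forelli type extends these functions to a ball of definite size, and the covering splits over that ball (Lemma~\ref{Lem_Gap}). A linear projection can distort the metric of $X$ without bound, and we remove the distortion by averaging over Gaussian projections.

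\textbf{Varieties as metric measure spaces.} For irreducible $X$ let $\Xhat$ be the completion of $(\Xreg,d)$. It is equal to $X$ if $X$ is smooth and complete. The terminology of the next statement is that of Heinonen and Koskela \cite{HK} and is recalled in Section~\ref{Sec_Metric}.

\begin{theoremB}
Suppose that $X$ is irreducible of dimension $n$ and is
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item an algebraic subvariety of $\C^N$ of degree at most $D$, or
\item a compact analytic subset, of volume at most $V$, of a Hermitian manifold $M$, contained in a given compact set $M_0\subset M$.
\end{enumerate}
Then $\Xhat$ is a proper geodesic Ahlfors $2n$-regular space which supports a $p$-Poincaré inequality for every $p>2$. If $n\geq2$, it is a Loewner space. The constants depend only on $p,n,D$ in case \textup{(a)} and on $p,n,V,M,M_0$ in case \textup{(b)}. In both cases the $2$-Poincaré inequality can fail.
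\end{theoremB}

The positive assertions are Theorem~\ref{Th_PI}. The $2$-Poincaré inequality fails on a smooth affine quadric and on the normal surface $xy=z^3$ (Examples~\ref{Ex_Quadric} and~\ref{Ex_A2}). Theorem~B makes nonlinear potential theory available on singular varieties: for $p>2$ we obtain Hölder continuity, the Harnack inequality and the Liouville theorem for $p$-harmonic functions (Corollary~\ref{Cor_Harnack}).

\textbf{The first eigenvalue.} Gromov \cite{Gro} bounded the number of small eigenvalues of an algebraic variety in terms of its degree. For a family $X_s$ degenerating at $s=0$ he obtained a lower bound of the form $\lambda_1(X_s)\geq c|s|^\alpha$. Dai and Yoshikawa \cite{DY} replaced it by the optimal bound $c/|\log|s||$ for one-parameter families of curves with reduced special fiber, using analytic torsion. Cao \cite{Cao} extended their bound to one-parameter Kähler degenerations of any dimension. In these results the constant depends on the family. We give a bound which involves only the variety itself. Projective varieties carry the Fubini--Study metric.

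\begin{theoremC}
Let $X\subset\PP^N$ be an irreducible variety of dimension $n$ and degree $D$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $2<p\leq3$ and $u\in C^1(\Xreg)$ with $|\nabla u|\in L^p$,
\[
\Big(\fint_X|u-u_X|^p\,d\mu\Big)^{1/p}\leq\frac{C_nD}{\sqrt{p-2}}\Big(\fint_X|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
\item If $X$ is smooth and $\Ric\geq-K$ with $K\geq2$, then
\[
\lambda_1(X)\geq\frac{c_n}{D^2\log(DK)}.
\]
\end{enumerate}
Here $C_n$ and $c_n>0$ depend only on $n$.
\end{theoremC}

The two parts are Theorems~\ref{Th_Projective} and~\ref{Th_Eigenvalue}. Example~\ref{Ex_Chain} shows that the factors $D^2$ and $\log K$ in (ii) are needed simultaneously. The proof of (i) is a slicing argument, in the spirit of the integral geometry used in \cite{Gro}. In a general Hermitian manifold, Theorem~B gives the bound $\lambda_1\geq c/\log K$. It follows that the lower bound of \cite{DY,Cao} holds over a base of any dimension, with $|s|$ replaced by the distance to the discriminant (Corollary~\ref{Cor_Families}).

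\textbf{Organization.} Section~\ref{Sec_Inner} contains the volume estimates for inner balls. Section~\ref{Sec_Coverings} proves a Poincaré inequality on branched coverings of a ball, and Section~\ref{Sec_Local} deduces Theorem~A from it. Section~\ref{Sec_Metric} proves Theorem~B. Section~\ref{Sec_Projective} proves Theorem~C and treats degenerating families.

\section{Inner balls of analytic sets}\label{Sec_Inner}

In this section we fix the notation and show that inner balls have at least Euclidean volume. It follows that a connected piece of $\Xreg$ which is small in $\C^N$ is also small for the inner metric.

Throughout the paper, functions called $u$ or $v$ are real valued, and $C_n$ denotes a constant which depends only on $n$ and may change from line to line. We set
\[
\omega:=\pi^n/n!\qquad\text{and}\qquad\kappa_p:=(p-2)^{-1/2}\quad\text{for }2<p\leq3 .
\]
Let $X$ be a closed analytic subset of pure dimension $n$ of an open set $\Omega\subset\C^N$. The distance $d$ is infinite between different connected components of $\Xreg$. Inner balls are open and connected, and $B(x,r)\subset\BB(x,r)$. We use the following classical facts, in which $y\in X$ and $\BB(y,r)\subset\Omega$.
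\begin{enumerate}[label=\textup{(M\arabic*)},leftmargin=*]
\item\label{M1} The ratio $\mu(X\cap\BB(y,r))/(\omega r^{2n})$ is nondecreasing in $r$ and is at least $1$. It is at most $D$ if $X\subset\C^N$ is algebraic of degree $D$ (see \cite{Chi}).
\item\label{M2} If $\varphi\geq0$ is a smooth convex function on $\C^N$, then
\[
\varphi(y)\leq\frac1{\omega r^{2n}}\int_{X\cap\BB(y,r)}\varphi\,d\mu .
\]
This is the mean value inequality for subharmonic functions on a minimal variety \cite{MS}.
\end{enumerate}

The next lemma is the usual volume estimate for geodesic balls of a minimal submanifold. We include the proof because $\Xreg$ is not complete.

\begin{lemma}\label{Lem_Volume}
If $x\in\Xreg$ and $\BB(x,r)\subset\Omega$, then $\mu(B(x,r))\geq\omega r^{2n}$.
\end{lemma}

\begin{proof}
Set $\rho:=d(x,\cdot)$, $V(s):=\mu(B(x,s))$ and $f(y):=|y-x|^2/2$. Since $\Xreg$ is minimal, the Laplacian of $f$ on $\Xreg$ is equal to $2n$. Moreover $|\nabla f(y)|\leq|y-x|\leq\rho(y)$. For $0<s<t<r$ consider the locally Lipschitz function
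\[
\varphi:=\min\{1,(t-\rho)_+/(t-s)\},
\]
which vanishes outside $\BB(x,t)$.

The compact set $\sing(X)\cap\overline{\BB(x,t)}$ has zero $(2n-1)$-dimensional Hausdorff measure. Cover it by finitely many balls $\BB(y_i,r_i)$ centered on it, with $\sum r_i^{2n-1}<\eta$, and set
\[
\chi(y):=\min\Big\{1,\ \min_i\,(|y-y_i|/r_i-1)_+\Big\}.
\]
By \ref{M1}, for small $\eta$ we have $\mu(X\cap\BB(y_i,2r_i))\leq C'r_i^{2n}$ with $C'$ independent of $\eta$. Hence $\int|\nabla\chi|\,d\mu$ and $\mu(\{\chi\neq1\})$ tend to $0$ with $\eta$. The function $\chi\varphi$ has compact support in $\Xreg$. Integrating by parts against it and letting $\eta\to0$, we get
\[
2nV(s)\leq2n\int\varphi\,d\mu=-\int\langle\nabla\varphi,\nabla f\rangle\,d\mu\leq t\,\frac{V(t)-V(s)}{t-s}.
\]
Thus $(\log V)'(s)\geq2n/s$ for almost every $s$. Since $\log V$ is nondecreasing, $V(s)/s^{2n}$ is nondecreasing. Its limit at $s=0$ is $\omega$, because $x$ is a regular point.
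\end{proof}

\begin{cor}\label{Cor_Diameter}
Suppose $x\in\Xreg$, $\BB(x,2\rho)\subset\Omega$ and $\mu(X\cap\BB(x,2\rho))\leq\Theta(2\rho)^{2n}$. Then the connected component of $\Xreg\cap\BB(x,\rho)$ containing $x$ lies in $B(x,L\rho)$, where $L:=2\lceil4^n\Theta/\omega\rceil$.
\end{cor}

\begin{proof}
Suppose not. By connectedness the component contains points $y_j$ with $d(x,y_j)=2j\rho$ for $j=0,\dots,L/2$. The balls $B(y_j,\rho)$ are disjoint and lie in $\BB(x,2\rho)$. Lemma~\ref{Lem_Volume} gives $(L/2+1)\omega\leq4^n\Theta$, a contradiction.
\end{proof}

\section{Functions on branched coverings}\label{Sec_Coverings}

In this section we prove a Poincaré inequality on a branched covering of a ball, for the flat metric pulled back from the ball. The constant depends on the number of sheets but not on the branch locus. We begin with two lemmas on single-valued functions. We denote by $\DD_r$ the ball of radius $r$ centered at the origin of $\C^n$, and by $\sigma$ the invariant probability measure on the unit sphere $S$ of $\C^n$.

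\subsection{Two lemmas on the ball}

The first lemma says that an analytic subset can be ignored in the inequalities of Poincaré and Morrey. We need the behavior of the second constant as $p\to2$.

\begin{lemma}\label{Lem_Euclidean}
Let $U\subset\C^k$ be a ball of radius $\rho$, let $\Sigma\subsetneq U$ be a closed analytic subset, and let $v$ be locally Lipschitz on $U\setminus\Sigma$. Let $2<p\leq3$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item We have $\fint_U\fint_U|v(z)-v(z')|^p\,dz\,dz'\leq C_k\,\rho^p\fint_U|\nabla v|^p$.
\item If $k=1$, then $\osc_{U\setminus\Sigma}v\leq C_0\,\kappa_p\,\rho\,\big(\fint_U|\nabla v|^p\big)^{1/p}$ for an absolute constant $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\rho=1$ and $|\nabla v|\in L^p$. Fix $z\in U\setminus\Sigma$. Since $\Sigma$ has real codimension at least two, almost every ray from $z$ misses it. Integration along rays therefore gives the usual potential estimate
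\[
\fint_U|v(z)-v(z')|\,dz'\leq C_k\int_U\frac{|\nabla v(w)|}{|w-z|^{2k-1}}\,dw .
\]
In particular $v$ is integrable and $|v(z)-v_U|$ is bounded by the right-hand side. Young's inequality gives (i).

For (ii) let $p'=p/(p-1)$. We have $\int_{|w|<2}|w|^{-p'}dw\leq C/(p-2)$ with $C$ absolute. By Hölder's inequality, $|v(z)-v_U|\leq C(p-2)^{-1/p'}\|\nabla v\|_p$. Finally $1/p'=1/2+(p-2)/(2p)$, and $(p-2)^{-(p-2)/(2p)}$ is bounded on $(2,3]$.
\end{proof}

The second lemma is a known quantitative form of the theorems of Hartogs and Forelli on functions which are holomorphic along lines; see \cite{For,Ale}.

\begin{lemma}\label{Lem_Lines}
There exists $T=T(n)\geq2$ with the following property. Let $h$ be a germ of holomorphic function at $z\in\C^n$ and let $E\subset S$ be a measurable set with $\sigma(E)\geq1/2$. Suppose that, for every $\theta\in E$, the germ $t\mapsto h(z+t\theta)$ extends holomorphically to $\{|t|<T\}$, with a bound $H$ independent of $\theta$. Then $h$ extends holomorphically to the ball of radius $2$ centered at $z$.
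\end{lemma}

\begin{proof}
Let $P$ be a homogeneous polynomial of degree $k\geq1$ with $\sup_S|P|=|P(\theta_0)|=1$, where $\theta_0\in S$. The function $\psi:=k^{-1}\log|P|$ is subharmonic, it is nonpositive on $S$, and $\psi(\theta_0/2)=-\log2$. The Poisson kernel of the unit ball at $\theta_0/2$, relative to $\sigma$, is bounded below by a constant $a=a(n)>0$. Hence
\[
-\log2\leq a\int_S\psi\,d\sigma\leq\frac a2\sup_E\psi .
\]
With $\gamma:=4^{1/a}$, this shows that $\sup_S|P|\leq\gamma^k\sup_E|P|$ for every homogeneous polynomial $P$ of degree $k$.

Set $T:=2\gamma$ and expand $h(z+w)=\sum_kh_k(w)$ in homogeneous polynomials. Cauchy's inequalities give $|h_k|\leq HT^{-k}$ on $E$. Therefore $|h_k|\leq H2^{-k}$ on $S$, and the series converges locally uniformly for $|w|<2$.
\end{proof}

\subsection{The values of a function on connected sheets}

\begin{definition}
Let $U\subset\C^n$ be a ball and let $\Sigma\subsetneq U$ be a closed analytic subset. A \textit{bounded covering} of $U\setminus\Sigma$ is a locally biholomorphic finite covering map $\pi:Y\to U\setminus\Sigma$, where $Y$ is a bounded complex submanifold of some $\C^N$.
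\end{definition}

We denote by $\nu$ the pull-back of the Lebesgue measure to $Y$, and by $|\nabla^\pi u|$ the norm of the gradient for the pull-back of the Euclidean metric.

\textbf{Setup.} Set $R_n:=T+1$, with $T$ as in Lemma~\ref{Lem_Lines}. For the rest of this section, $\pi:Y\to\DD_{R_n}\setminus\Sigma$ is a bounded covering with $m$ sheets, $Z$ is a connected component of $\pi^{-1}(\DD_1\setminus\Sigma)$, and $u\in C^1(Y)$. For $z\notin\Sigma$ let
\[
v_1(z)\leq\dots\leq v_m(z)
\]
be the values of $u$ on $\pi^{-1}(z)$. Locally the $v_i$ are obtained by ordering $m$ functions $u_1,\dots,u_m$ of class $C^1$, so they are locally Lipschitz. The gradients of two Lipschitz functions agree almost everywhere on the set where the functions agree. Hence at almost every point the $\nabla v_i$ are a permutation of the $\nabla u_j$. The same holds for the restrictions of these functions to any complex line.

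For $z\in\DD_1\setminus\Sigma$ and $\theta\in S$ consider the disc
\[
\ell_{z,\theta}:=\{z+t\theta:|t|<T\}\subset\DD_{R_n}.
\]
It meets $\Sigma$ in a discrete set, because $z\notin\Sigma$.

\begin{lemma}[no large gaps]\label{Lem_Gap}
Let $z\in\DD_1\setminus\Sigma$ and $\eta\geq0$. Suppose there is a measurable set $E\subset S$ with $\sigma(E)\geq1/2$ such that
\[
\osc_{\ell_{z,\theta}\setminus\Sigma}v_i\leq\eta\qquad\text{for all }\theta\in E\text{ and }1\leq i\leq m .
\]
Then $|u(y)-u(y')|\leq2m\eta$ for all $y,y'\in Z\cap\pi^{-1}(z)$.
\end{lemma}

\begin{proof}
Suppose $u(y')-u(y)>2m\eta$. Then there is an index $j$ such that
\[
u(y)\leq v_j(z),\qquad v_{j+1}(z)\leq u(y'),\qquad v_{j+1}(z)-v_j(z)>2\eta .
\]
Let $c$ be the midpoint of $v_j(z)$ and $v_{j+1}(z)$. The open set
\[
U:=\{\zeta\in\DD_{R_n}\setminus\Sigma:\ v_j(\zeta)<c<v_{j+1}(\zeta)\}
\]
contains $z$, and by hypothesis it contains $\ell_{z,\theta}\setminus\Sigma$ for every $\theta\in E$.

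Choose a linear form $w$ on $\C^N$ which is injective on $\pi^{-1}(z)$. For $\zeta\in U$ define a monic polynomial of degree $j$ in $\tau$ by
\[
P(\zeta,\tau):=\prod_{\pi(q)=\zeta,\ u(q)<c}\big(\tau-w(q)\big).
\]
The function $u$ does not take the value $c$ over $U$, so the set of sheets in this product is locally constant. Thus the coefficients of $P$ are holomorphic on $U$. They are bounded because $Y$ is bounded. By Riemann's extension theorem, they extend holomorphically to the disc $\ell_{z,\theta}$ for each $\theta\in E$, with the same bound. By Lemma~\ref{Lem_Lines}, their germs at $z$ extend to the ball of radius $2$ centered at $z$, which contains $\DD_1$. Let $\widetilde P$ be the polynomial with the extended coefficients.

The function $q\mapsto\widetilde P(\pi(q),w(q))$ is holomorphic on the connected manifold $Z$. It vanishes near $y$, because $u(y)<c$. Hence it vanishes at $y'$, that is, $P(z,w(y'))=0$. Since $w$ is injective on the fiber, this means that $u(y')<c$, a contradiction.
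\end{proof}

\begin{prop}\label{Prop_Covering}
For $2<p\leq3$ we have
\[
\int_Z\int_Z|u(y)-u(y')|^p\,d\nu(y)\,d\nu(y')\leq C_n\,\kappa_p^p\,m^{5}\int_Y|\nabla^\pi u|^p\,d\nu .
\]
\end{prop}

\begin{proof}
Define $G\geq0$ on $\DD_{R_n}\setminus\Sigma$ by $G(z)^p:=\sum_{\pi(y)=z}|\nabla^\pi u(y)|^p$, so that $\int G^p=\int_Y|\nabla^\pi u|^p\,d\nu$. We may assume that this integral is finite. For $z\in\DD_1\setminus\Sigma$ set
\[
g(z,\theta):=\fint_{|t|<T}G(z+t\theta)^p\,dt,\qquad
\eta(z):=C_0\,\kappa_p\,T\Big(2\int_Sg(z,\theta)\,d\sigma(\theta)\Big)^{1/p}.
\]
Integrating first in $z$, we find
\begin{equation}\label{Eq_Eta}
\int_{\DD_1}\eta^p\leq C_n\kappa_p^p\int_{\DD_{R_n}}G^p .
\end{equation}
Suppose $\eta(z)$ is finite. By Markov's inequality, $g(z,\theta)$ is at most twice its mean for all $\theta$ in a set of measure at least $1/2$. For these $\theta$, Lemma~\ref{Lem_Euclidean}~(ii) shows that each $v_i$ has oscillation at most $\eta(z)$ on $\ell_{z,\theta}\setminus\Sigma$. Thus Lemma~\ref{Lem_Gap} applies at $z$ with $\eta=\eta(z)$.

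Since $\DD_1\setminus\Sigma$ is connected, $Z$ is a covering of it. Let $v(z)$ be the minimum of $u$ on $Z\cap\pi^{-1}(z)$. Then $v$ is locally Lipschitz and $|\nabla v|\leq G$ almost everywhere. For $y,y'\in Z$ lying over $z,z'$, Lemma~\ref{Lem_Gap} gives
\[
|u(y)-u(y')|\leq2m\,\eta(z)+|v(z)-v(z')|+2m\,\eta(z').
\]
Raise this to the power $p$ and integrate. There are at most $m^2$ pairs $(y,y')$ over each pair $(z,z')$. The result follows from \eqref{Eq_Eta} and Lemma~\ref{Lem_Euclidean}~(i), since $m^{p+2}\leq m^5$ and $\kappa_p\geq1$.
\end{proof}

\begin{rmq}\label{Rmq_Scaling}
If $\DD_1$ and $\DD_{R_n}$ are replaced by $\DD_a$ and $\DD_{aR_n}$, the right-hand side is multiplied by $a^{2n+p}$. Hence the inequality holds as stated for every $a\leq1$.
\end{rmq}

\section{The local Poincaré inequality}\label{Sec_Local}

In this section we prove Theorem~A. We first show that most linear maps $\C^N\to\C^n$ exhibit a piece of $X$ as a branched covering of a ball of definite size. We then average Proposition~\ref{Prop_Covering} over these maps.

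\subsection{Gaussian projections}

A \textit{Gaussian matrix} is a matrix whose entries are independent standard complex Gaussian variables. We write $\Prob$ and $\E$ for probability and expectation.

\begin{lemma}\label{Lem_Gaussian}
Let $Q$ be a Gaussian $n\times n$ matrix. Then $\E|\det Q|^2=n!$, and
\[
\E\big(|\det Q|^2\,\|Q^{-1}\|^p\big)\leq C_n\qquad\text{for }2<p\leq3 .
\]
\end{lemma}

\begin{proof}
Gram--Schmidt orthogonalization shows that $|\det Q|$ is distributed as $|\xi_1|\cdots|\xi_n|$, where the $\xi_k$ are independent standard Gaussian vectors in $\C^k$. This gives the first assertion, and it shows that $\E|\det Q|^{-3/2}$ is finite. We have
\[
|\det Q|^2\|Q^{-1}\|^p=|\det Q|^{2-p}\|\adj Q\|^p\leq\big(1+|\det Q|^{-1}\big)\big(1+\|\adj Q\|^3\big).
\]
All moments of the adjugate matrix $\adj Q$ are finite, so Hölder's inequality concludes the proof.
\end{proof}

Let $A$ be a Gaussian $n\times N$ matrix. For $y\in\Xreg$ let $A_y$ be the restriction of $A$ to the tangent space $T_yX$. In an orthonormal basis it is a Gaussian $n\times n$ matrix. The real Jacobian of $A|_X$ at $y$ is $J_A(y):=|\det A_y|^2$.

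\begin{prop}\label{Prop_Projections}
For $\Theta\geq1$ there exist $\varepsilon,r_0\in(0,1/2]$, depending only on $n$ and $\Theta$, with the following property. Let $X$ be a closed analytic subset of pure dimension $n$ of $\BB(0,2)$, with $0\in X$ and $\mu(X)\leq4^n\Theta$. Then there is $t\in[1/2,1]$ such that, with probability at least $3/4$, the following three conditions hold:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $|Ay|>\varepsilon$ for every $y\in X$ with $|y|=t$;
\item $|Ay|<\varepsilon/R_n$ for every $y\in X\cap\BB(0,r_0)$;
\item $\int_XJ_A\,d\mu\leq12\,n!\,4^n\Theta$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in X$ with $|y|\leq1$ and for $0<s\leq1/2$ set
\[
O(y,s):=\sup\{|A(y'-y)|:\ y'\in X\cap\BB(y,s)\}.
\]
Let $q\geq2$ be an even integer. Applying \ref{M2} on the balls $\BB(y',s)\subset\BB(y,2s)$, we get
\[
O(y,s)^q\leq\frac1{\omega s^{2n}}\int_{X\cap\BB(y,2s)}|A(w-y)|^q\,d\mu(w).
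\]
By \ref{M1}, $\mu(X\cap\BB(y,2s))\leq4^n\Theta(2s)^{2n}$. The vector $A(w-y)$ is $|w-y|$ times a standard Gaussian vector in $\C^n$. Hence
\begin{equation}\label{Eq_Moments}
\E\,O(y,s)^q\leq C(n,q)\,\Theta\,s^q .
\end{equation}

We first treat (a). Let $0<\varepsilon\leq1/2$. By averaging over $t$, there is $t\in[1/2,1]$ such that the set of points $y\in X$ with $t-\varepsilon<|y|<t+\varepsilon$ has volume at most $4\varepsilon\mu(X)$. Let $y_1,\dots,y_k$ be a maximal $\varepsilon$-separated subset of $X\cap\{|y|=t\}$. The balls $\BB(y_i,\varepsilon/2)$ are disjoint, so \ref{M1} gives $k\leq C_n\Theta\varepsilon^{1-2n}$. Set $b:=\varepsilon^{-1/(4n)}\geq1$. From \eqref{Eq_Moments} with $q=8n^2$, and from $|y_i|\geq1/2$, we obtain
\[
\Prob\big(O(y_i,\varepsilon)>b\varepsilon\big)\leq C_n\Theta\,\varepsilon^{2n},\qquad
\Prob\big(|Ay_i|\leq2b\varepsilon\big)\leq C_n\,\varepsilon^{2n-1/2}.
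\]
If none of these $2k$ events occurs, then (a) holds, because the balls $\BB(y_i,\varepsilon)$ cover $X\cap\{|y|=t\}$. Thus (a) fails with probability at most $C_n\Theta^2\varepsilon^{1/2}$. We fix $\varepsilon$ so that this is at most $1/12$.

By \eqref{Eq_Moments} with $y=0$ and $q=2$, condition (b) fails with probability at most $C_n\Theta r_0^2/\varepsilon^2$. We fix $r_0$ so that this is at most $1/12$. Finally $\E\int_XJ_A\,d\mu=n!\,\mu(X)$, so (c) fails with probability at most $1/12$.
\end{proof}

\subsection{Averaging over projections}

\begin{theorem}\label{Th_Local}
For $n\geq1$ and $\Theta\geq1$ there exist $C$ and $\Lambda\geq1$, depending only on $n$ and $\Theta$, with the following property. Let $X$ be a closed analytic subset of pure dimension $n$ of an open set $\Omega\subset\C^N$. Suppose $x\in\Xreg$, $\BB(x,R)\subset\Omega$ and $\mu(X\cap\BB(x,R))\leq\Theta R^{2n}$. Let $0<r\leq R/\Lambda$, $B:=B(x,r)$ and $2<p\leq3$. Then every $u\in C^1(B(x,\Lambda r))$ with $|\nabla u|\in L^p$ is integrable on $B$, and
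\begin{equation}\label{Eq_Local}
\Big(\fint_B|u-u_B|^p\,d\mu\Big)^{1/p}\leq C\kappa_p\,r\Big(\fint_{B(x,\Lambda r)}|\nabla u|^p\,d\mu\Big)^{1/p}.
\end{equation}
\end{theorem}

\begin{proof}
In this proof $C$ depends only on $n$ and $\Theta$. Take $\varepsilon,r_0$ from Proposition~\ref{Prop_Projections} and $L\geq2$ from Corollary~\ref{Cor_Diameter}, and set $\Lambda:=L/r_0$. After a translation and a dilation we have $x=0$ and $r=r_0$. Then $R\geq\Lambda r=L\geq2$, and \ref{M1} gives $\mu(X\cap\BB(0,2))\leq4^n\Theta$. We apply Proposition~\ref{Prop_Projections} to $X\cap\BB(0,2)$. Let $\mathcal A$ be the set of matrices satisfying (a), (b) and (c).

\medskip
\noindent\emph{Step 1: the covering attached to a projection.} Fix $A\in\mathcal A$ and set
\[
X':=X\cap\BB(0,t)\cap A^{-1}(\DD_\varepsilon).
\]
By (a), the map $A:X'\to\DD_\varepsilon$ is proper. Its fibers are compact analytic subsets of $\C^N$, so they are finite. Hence it is a branched covering \cite{Chi}. This means that there is a closed analytic subset $\Sigma\subsetneq\DD_\varepsilon$ such that $X'\cap A^{-1}(\Sigma)$ has dimension less than $n$ and contains $\sing(X')$, and its complement in $X'$ is a locally biholomorphic finite covering of $\DD_\varepsilon\setminus\Sigma$.

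Let $W$ be the connected component of $X'\cap\Xreg$ containing $0$, and set $Y:=W\setminus A^{-1}(\Sigma)$. This set is open and closed in $X'\setminus A^{-1}(\Sigma)$, so $\pi:=A|_Y$ is a bounded covering of $\DD_\varepsilon\setminus\Sigma$. Its number of sheets $m$ satisfies $m\,\omega\varepsilon^{2n}=\int_YJ_A\,d\mu$. Thus $m\leq C$ by (c). By Corollary~\ref{Cor_Diameter} with $\rho=1$, we have $Y\subset B(0,L)$.

The ball $B$ is a connected manifold contained in $\BB(0,r_0)$. By (b), it lies in $W$ and is mapped into $\DD_{\varepsilon/R_n}$. It remains connected after the removal of the proper analytic subset $B\cap A^{-1}(\Sigma)$. Hence, up to a set of measure zero, $B$ lies in a single connected component $Z$ of $\pi^{-1}(\DD_{\varepsilon/R_n}\setminus\Sigma)$.

\medskip
\noindent\emph{Step 2: a weighted inequality.} On $Y$ we have $d\nu=J_A\,d\mu$ and $|\nabla^\pi u(y)|\leq\|A_y^{-1}\|\,|\nabla u(y)|$. Proposition~\ref{Prop_Covering} and Remark~\ref{Rmq_Scaling} give, for every $A\in\mathcal A$,
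\begin{equation}\label{Eq_Weighted}
\begin{split}
\int_B\int_B|u(y)-u(y')|^pJ_A(y)J_A(y')\,&d\mu(y)\,d\mu(y')\\
&\leq C\kappa_p^p\int_{B(0,L)}|\nabla u(y)|^p\,J_A(y)\|A_y^{-1}\|^p\,d\mu(y).
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3: removing the weights.} The law of $J_A(y)$ depends only on $n$, and $J_A(y)>0$ almost surely. Choose $\delta=\delta(n)>0$ such that $\Prob(J_A(y)<\delta)\leq1/8$. For any two points $y,y'$, with probability at least $1/2$ we have at once $A\in\mathcal A$, $J_A(y)\geq\delta$ and $J_A(y')\geq\delta$. Hence
\[
\E\big(\mathbf 1_{\mathcal A}\,J_A(y)J_A(y')\big)\geq\delta^2/2 .
\]
Integrate \eqref{Eq_Weighted} over $\mathcal A$, using this bound on the left and Lemma~\ref{Lem_Gaussian} on the right. We obtain
\[
\int_B\int_B|u(y)-u(y')|^p\,d\mu(y)\,d\mu(y')\leq C\kappa_p^p\int_{B(0,L)}|\nabla u|^p\,d\mu .
\]
In particular $u\in L^p(B)$. We have $\mu(B)\geq\omega r_0^{2n}$ by Lemma~\ref{Lem_Volume} and $\mu(B(0,L))\leq\Theta L^{2n}$ by \ref{M1}. Now \eqref{Eq_Local} follows from Jensen's inequality.
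\end{proof}

\begin{rmq}\label{Rmq_Sobolev}
By Meyers--Serrin approximation on the manifold $B(x,\Lambda r)$, inequality \eqref{Eq_Local} holds for every $u\in W^{1,p}_{\mathrm{loc}}(B(x,\Lambda r))$ with $|\nabla u|\in L^p$. No condition is imposed on $u$ along the singular set.
\end{rmq}

\section{Varieties as metric measure spaces}\label{Sec_Metric}

In this section we prove Theorem~B and apply it to $p$-harmonic functions. We then show by examples that the range $p>2$ and the factor $\kappa_p$ are optimal.

\subsection{The Poincaré and Loewner properties}

We recall some definitions from \cite{HK,HKST}. A metric measure space is \textit{Ahlfors $q$-regular} if every ball whose radius $r$ is at most the diameter has measure comparable to $r^q$. A Borel function $g\geq0$ is an \textit{upper gradient} of $u$ if $|u(a)-u(b)|\leq\int_\gamma g$ for every rectifiable path $\gamma$ from $a$ to $b$. The space \textit{supports a $p$-Poincaré inequality} if there are constants $C$ and $\Lambda$ such that
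\begin{equation}\label{Eq_PI}
\fint_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\leq Cr\Big(\fint_{B(x,\Lambda r)}g^p\,d\mu\Big)^{1/p}
\end{equation}
for all balls, all continuous functions $u$ and all upper gradients $g$ of $u$. An Ahlfors $q$-regular space is a \textit{Loewner space} if the $q$-modulus of the family of paths joining two disjoint nondegenerate continua $E$ and $F$ is bounded below by a positive nonincreasing function of $\dist(E,F)/\min\{\diam E,\diam F\}$.

If $X$ is irreducible, then $\Xreg$ is connected. We extend $\mu$ by zero to the completion $\Xhat$ of $(\Xreg,d)$.

\begin{theorem}\label{Th_PI}
Let $X$ be as in case \textup{(a)} or \textup{(b)} of Theorem~B. Then $\Xhat$ is proper, geodesic and Ahlfors $2n$-regular, and it supports a $p$-Poincaré inequality for every $p>2$. If $n\geq2$, it is a Loewner space. In case \textup{(b)} we also have
\begin{equation}\label{Eq_Global}
\Big(\fint_X|u-u_X|^p\,d\mu\Big)^{1/p}\leq C\kappa_p\Big(\fint_X|\nabla u|^p\,d\mu\Big)^{1/p}\qquad\text{for }2<p\leq3,
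\end{equation}
with $C$ independent of $p$. All constants depend only on the data listed in Theorem~B.
\end{theorem}

\begin{proof}
We first consider balls centered in $\Xreg$. In case (a), Lemma~\ref{Lem_Volume} and \ref{M1} give
\[
\omega r^{2n}\leq\mu(B(x,r))\leq D\omega r^{2n}\qquad\text{for all }r>0,
\]
and Theorem~\ref{Th_Local} with $\Theta=\max\{1,D\omega\}$ gives \eqref{Eq_Local} for all $r>0$.

In case (b), there is $R>0$ such that every point of $M_0$ is the center of a coordinate ball of radius $R$ on which Hermitian and Euclidean lengths differ by a factor of at most $2$. In such a ball the Euclidean volume of $X$ is at most $4^nV$. Small inner balls for the two metrics are nested up to a factor $2$ in the radius. Hence there is $r_1>0$ such that, for $r\leq r_1$, the volume $\mu(B(x,r))$ is comparable to $r^{2n}$ and \eqref{Eq_Local} holds, with larger $C$ and $\Lambda$.

Let $\{x_i\}$ be a maximal $r_1/4$-separated subset of $\Xreg$. The lower bound on volumes bounds its cardinality. The balls $B(x_i,r_1/4)$ cover the connected space $\Xreg$. Thus any two of the $x_i$ are linked by a chain of bounded length in which consecutive points are at distance less than $r_1/2$. In particular the diameter of $\Xreg$ is bounded. Write $B_i:=B(x_i,r_1)$. For consecutive points $x_i,x_j$ the intersection $B_i\cap B_j$ contains $B(x_i,r_1/2)$, so \eqref{Eq_Local} bounds $|u_{B_i}-u_{B_j}|$ by the right-hand side of \eqref{Eq_Global}. Summing along chains and then over the balls $B_i$ gives \eqref{Eq_Global}. Enlarge $\Lambda$ so that $\Lambda r_1$ exceeds the diameter. Then \eqref{Eq_Global} implies \eqref{Eq_Local} for $r\geq r_1$. The volume estimates extend to all $r\leq\diam\Xreg$ as well.

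Now let $\xi\in\Xhat$, and choose $x\in\Xreg$ with $d(x,\xi)<r/2$. We have
\[
B(x,r/2)\subset B(\xi,r)\cap\Xreg\subset B(x,2r),\qquad B(x,2\Lambda r)\subset B(\xi,3\Lambda r).
\]
So the volume estimates and \eqref{Eq_Local} hold for all balls of $\Xhat$, with larger constants. A complete Ahlfors regular space is proper, and a proper length space is geodesic.

Let $u$ be continuous, with an upper gradient $g$ which lies in $L^p$ on an open subset of $\Xhat$. On the regular part of this subset, $u$ belongs to $W^{1,p}_{\mathrm{loc}}$ and $|\nabla u|\leq g$ almost everywhere \cite{HKST}. By Remark~\ref{Rmq_Sobolev} and Hölder's inequality, \eqref{Eq_PI} holds for $2<p\leq3$. It then holds for all $p>2$, again by Hölder's inequality.

Finally, a proper geodesic Ahlfors $q$-regular space with $q>1$ which supports a $q$-Poincaré inequality is a Loewner space, quantitatively \cite[Corollary~5.13]{HK}. For $n\geq2$ this applies with $q=2n>2$.
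\end{proof}

A function on an open subset of $\Xhat$ is \textit{$p$-harmonic} if it locally minimizes the integral of the $p$-th power of its minimal weak upper gradient. On a smooth variety this is the usual notion.

\begin{cor}\label{Cor_Harnack}
Let $X$ be as in Theorem~B and let $p>2$. Then $p$-harmonic functions on open subsets of $\Xhat$ are locally Hölder continuous. There is a constant $C$, depending only on the data of Theorem~B, such that
\[
\sup_{B(\xi,r)}u\leq C\inf_{B(\xi,r)}u
\]
for every nonnegative $p$-harmonic function $u$ on $B(\xi,Cr)$. In case \textup{(a)}, every nonnegative $p$-harmonic function on $\Xhat$ is constant.
\end{cor}

\begin{proof}
Kinnunen and Shanmugalingam \cite{KS} prove Hölder continuity and the Harnack inequality on every complete doubling space which supports a $q$-Poincaré inequality for some $q<p$. By Theorem~\ref{Th_PI} we may take $q=(p+2)/2$. For the last assertion, apply the Harnack inequality to $u-\inf u$ and let $r\to\infty$.
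\end{proof}

\subsection{The exponent two}

In the following examples $[a]$ denotes the truncation $\max\{-1,\min\{1,a\}\}$.

\begin{ex}\label{Ex_Quadric}
Let $\Gamma=\{xy=1\}\subset\C^2$ and $X=\Gamma\times\C^{n-1}$, and let $o=(1,1,0)$. For large $r$ set
\[
u:=\big[\,2\log|x|/\log r\,\big].
\]
The exchange of $x$ and $y$ is an isometry which fixes $o$ and changes the sign of $u$, so $u_{B(o,r)}=0$. The points $(x,y,w)\in X$ with $\sqrt r\leq|x|\leq r/4$ and $|w|\leq r/4$ lie in $B(o,r)$, and $u=1$ at these points. Hence the left-hand side of \eqref{Eq_PI} is bounded below independently of $r$.

By conformal invariance, $\int_\Gamma|\nabla u|^2=8\pi/\log r$. Moreover $|\nabla u|\leq1$ for large $r$. For fixed $\Lambda$ and $2\leq p\leq3$ we deduce that
\[
r\Big(\fint_{B(o,\Lambda r)}|\nabla u|^p\,d\mu\Big)^{1/p}\leq C\,r^{1-2/p}(\log r)^{-1/p}.
\]
For $p=2$ this tends to $0$, so $X$ does not support a $2$-Poincaré inequality. For $p=2+1/\log r$ it is at most $C(p-2)^{1/2}$. Thus the factor $\kappa_p$ in Theorem~A has the right order of growth in every dimension.
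\end{ex}

\begin{ex}\label{Ex_A2}
Let $X=\{xy=z^3\}\subset\C^3$. The parametrization $(a,b)\mapsto(a^3,b^3,ab)$ shows that $\Xhat$ is obtained from $\Xreg$ by adding the single point $0$. The map $h=x/y$ is holomorphic from $X\setminus\{0\}$ to $\PP^1$. For small $r$ set
\[
u:=\varphi\circ h,\qquad\varphi(w):=\big[\log|w|/\log(1/r)\big].
\]
By symmetry, $u_{B(0,r)}=0$. At a point of $X$ with $r/8\leq|x|\leq r/4$ and $|z|\leq r/4$ we have $|y|\leq r^2/8$, so $u=1$. The path $s\mapsto(sx,s^2y,sz)$ shows that such a point lies in $B(0,r)$. Hence the left-hand side of \eqref{Eq_PI} is again bounded below.

The fibers of $h$ are curves of degree at most $3$. The coarea formula and \ref{M1} give
\[
\int_{B(0,\Lambda r)}|\nabla u|^2\,d\mu\leq3\pi(\Lambda r)^2\int_\C|\nabla\varphi|^2=\frac{12\pi^2\Lambda^2r^2}{\log(1/r)} .
\]
So the right-hand side of \eqref{Eq_PI} with $p=2$ tends to $0$ with $r$. To make $u$ continuous at $0$, cut it off in a ball of radius $\delta$; the cut-off function has energy $O(\delta^2)$, so the estimates persist for small $\delta$. The argument is local, and it applies also to the projective closure of $X$.
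\end{ex}

\begin{rmq}\label{Rmq_Hypotheses}
(i) Inner balls cannot be replaced by Euclidean balls. On the parabola $y=x^2$, the Euclidean balls of radii $3a$ and $3\Lambda a$ centered at $(a,a^2)$ both meet the curve in two disjoint discs when $a$ is large.

(ii) Minimality and a volume bound do not suffice for Theorem~A. The catenoid of real dimension $k\geq3$ in $\R^{k+1}$ has Euclidean volume growth and two Euclidean ends. A function equal to $1$ on one end and to $-1$ on the other shows that \eqref{Eq_PI} fails on it for every $p<k$.
\end{rmq}

\section{Projective varieties and the first eigenvalue}\label{Sec_Projective}

In this section we prove Theorem~C. For a projective variety, Bertini's theorem can take the place of Lemma~\ref{Lem_Gap}, and it gives the optimal dependence on the degree. We then let $p$ tend to $2$ to estimate the first positive eigenvalue $\lambda_1$ of the Laplacian. The Fubini--Study metric is normalized so that lines have area $\pi$.

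\subsection{The dependence on the degree}

\begin{theorem}\label{Th_Projective}
Let $X\subset\PP^N$ be an irreducible variety of dimension $n$ and degree $D$. For $2<p\leq3$ and $u\in C^1(\Xreg)$ with $|\nabla u|\in L^p$, we have
\[
\Big(\fint_X|u-u_X|^p\,d\mu\Big)^{1/p}\leq C_n\,\kappa_p\,D\Big(\fint_X|\nabla u|^p\,d\mu\Big)^{1/p}.
\]
\end{theorem}

\begin{proof}
Let $A$ be a Gaussian $(n+1)\times(N+1)$ matrix. Almost surely it defines a finite map $\pi:X\to\PP^n$ of degree $D$. Choose a proper algebraic subset $\Sigma\subset\PP^n$, containing $\pi(\sing X)$, outside of which $\pi$ is an unramified covering. As in Section~\ref{Sec_Coverings}, let $v_1\leq\dots\leq v_D$ be the values of $u$ on the fibers, and let $\nabla^\pi$ be the gradient for the metric pulled back from $\PP^n$. On $\PP^n\setminus\Sigma$ set
\[
v:=\frac1D\sum_iv_i,\qquad G(z)^p:=\frac1D\sum_{\pi(y)=z}|\nabla^\pi u(y)|^p .
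\]

\medskip
\noindent\emph{Step 1: oscillation on the fibers.} By Bertini's theorem \cite[Theorem~3.3.1]{Laz}, the preimage of a general line $\ell\subset\PP^n$ is irreducible. (For $n=1$ the only line is $\PP^1$.) Hence $\pi^{-1}(\ell\setminus\Sigma)$ is connected, and its image under $u$ is an interval. This interval is the union of the intervals $v_i(\ell\setminus\Sigma)$, so its length is at most the sum of their lengths. Apply Lemma~\ref{Lem_Euclidean}~(ii) on two overlapping discs covering $\ell$, and then Hölder's inequality to the sum over $i$. For every $z\in\ell\setminus\Sigma$ we get
\[
v_D(z)-v_1(z)\leq\sum_i\osc_{\ell\setminus\Sigma}v_i\leq C\kappa_p\sum_i\Big(\fint_\ell|\nabla(v_i|_\ell)|^p\Big)^{1/p}\leq C\kappa_pD\Big(\fint_\ell G^p\Big)^{1/p},
\]
with $C$ absolute. Raise this to the power $p$ and average over the pairs $z\in\ell$ for the unitarily invariant measure. This gives
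\[
\fint_{\PP^n}(v_D-v_1)^p\leq(C\kappa_pD)^p\fint_{\PP^n}G^p .
\]

\medskip
\noindent\emph{Step 2: a weighted inequality.} We have $|\nabla v|\leq G$. Lemma~\ref{Lem_Euclidean}~(i), applied on a finite cover of $\PP^n$ by coordinate balls, shows that $\fint\fint|v(z)-v(z')|^p\leq C_n\fint G^p$. Let $J$ be the real Jacobian of $\pi$. Since $\mu(X)$ is $D$ times the volume of $\PP^n$, and $|u-v\circ\pi|\leq(v_D-v_1)\circ\pi$, we obtain
\begin{equation}\label{Eq_WeightedProjective}
\begin{split}
\fint_X\fint_X|u(y)-u(y')|^pJ(y)J(y')\,&d\mu(y)\,d\mu(y')\\
&\leq C_n(\kappa_pD)^p\fint_X|\nabla u|^p\,J\,\|(d\pi)^{-1}\|^p\,d\mu .
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3: removing the weights.} Fix $y\in\Xreg$. Choose orthonormal vectors $e_0,\dots,e_n$ in $\C^{N+1}$ such that $e_0$ represents $y$ and $e_1,\dots,e_n$ represent a basis of $T_yX$. Then $a:=Ae_0$ is a standard Gaussian vector in $\C^{n+1}$. The differential $d\pi_y$ sends $e_i$ to $|a|^{-1}$ times the orthogonal projection of $Ae_i$ on $a^\perp$. Hence in orthonormal bases $d\pi_y=Q/|a|$, where $Q$ is a Gaussian $n\times n$ matrix independent of $a$. By Lemma~\ref{Lem_Gaussian},
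\[
\E\big(J(y)\,\|(d\pi_y)^{-1}\|^p\big)=\E|a|^{p-2n}\cdot\E\big(|\det Q|^2\|Q^{-1}\|^p\big)\leq C_n .
\]
The law of $J(y)=|\det Q|^2|a|^{-2n}$ depends only on $n$, and $J(y)>0$ almost surely. As in Step~3 of the proof of Theorem~\ref{Th_Local}, $\E(J(y)J(y'))$ is bounded below by a positive constant depending only on $n$. Take expectations in \eqref{Eq_WeightedProjective} and apply Jensen's inequality.
\end{proof}

\subsection{Lower bounds for the first eigenvalue}

\begin{lemma}\label{Lem_Extrapolation}
Let $X$ be a closed connected Riemannian manifold with $\Ric\geq-K$, where $K\geq2$. Suppose that its heat kernel at time $1/K$ is bounded by $H/\mu(X)$. Suppose also that
\[
\Big(\fint_X|u-u_X|^2\,d\mu\Big)^{1/2}\leq P\kappa_p\Big(\fint_X|\nabla u|^p\,d\mu\Big)^{1/p}
\]
for all smooth $u$ and all $2<p\leq3$. Then
\[
\lambda_1(X)\geq\min\Big\{1,\ \frac2{eP^2(3+\log H)}\Big\}.
\]
\end{lemma}

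\begin{proof}
Suppose $\lambda:=\lambda_1(X)\leq1$. Let $u$ be an eigenfunction for $\lambda$ with $\fint u^2=1$, and set $f:=|\nabla u|^2$, so that $\fint f=\lambda$. Bochner's formula gives $\Delta f\geq-2(K+\lambda)f\geq-3Kf$. Hence $e^{3Kt}e^{t\Delta}f$ is nondecreasing in $t$. Taking $t=1/K$, we find $f\leq e^3H\lambda$.

The heat kernel has integral $1$, so $H\geq1$. Thus $p:=2+2/(3+\log H)$ lies in $(2,3]$. For this exponent,
\[
\fint_Xf^{p/2}\,d\mu\leq(e^3H\lambda)^{(p-2)/2}\lambda=e\,\lambda^{p/2}.
\]
Since $u_X=0$, the hypothesis gives $1\leq P^2\kappa_p^2\,e^{2/p}\lambda\leq\frac e2P^2(3+\log H)\,\lambda$.
\end{proof}

\begin{theorem}\label{Th_Eigenvalue}
Let $X$ be a compact connected complex submanifold of dimension $n$ of a Hermitian manifold $M$. Suppose that the induced metric satisfies $\Ric\geq-K$, where $K\geq2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
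\item If $M=\PP^N$ and $X$ has degree $D$, then $\lambda_1(X)\geq c_n/(D^2\log(DK))$.
\item If $X$ lies in a compact set $M_0$ and $\mu(X)\leq V$, then $\lambda_1(X)\geq c/\log K$, where $c>0$ depends only on $n,V,M,M_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Li and Tian \cite{LT}, the heat kernel of an $n$-dimensional projective submanifold is at most $C_nt^{-n}$ for $0<t\leq1$. By Theorem~\ref{Th_Projective}, Lemma~\ref{Lem_Extrapolation} applies with $P=C_nD$ and $H=C_nDK^n$.

(ii) By Li and Yau \cite{LY}, if $\Ric\geq-K$ and $t\leq1/K$, the heat kernel at $(t,x,y)$ is at most
\[
C_n\,\mu(B(x,\sqrt t))^{-1/2}\mu(B(y,\sqrt t))^{-1/2}.
\]
By the volume estimates of Theorem~\ref{Th_PI} and by \eqref{Eq_Global}, Lemma~\ref{Lem_Extrapolation} applies with $P=C$ and $H=CK^n$.
\end{proof}

When the base is a disc, the next corollary is the lower bound of \cite{DY,Cao}.

\begin{cor}\label{Cor_Families}
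Let $f:M\to S$ be a proper surjective holomorphic map with connected fibers between connected complex manifolds, with $\dim M>\dim S$. Suppose that $M$ is Kähler, and fix a Riemannian metric on $S$. Let $\Sigma\subset S$ be the set of critical values of $f$. For every compact set $S_0\subset S$ there is $c>0$ such that
\[
\lambda_1(f^{-1}(s))\geq\frac c{\log\big(2+1/\dist(s,\Sigma)\big)}\qquad\text{for all }s\in S_0\setminus\Sigma .
\]
\end{cor}

\begin{proof}
By the theorems of Remmert and Sard, $\Sigma$ is a proper analytic subset of $S$, so its complement is connected. Since the Kähler form is closed, the fibers over $S\setminus\Sigma$ all have the same volume. Those over $S_0$ lie in the compact set $M_0:=f^{-1}(S_0)$.

Set $\delta(s):=\min\{1,\dist(s,\Sigma)\}$. The map $f$ is Lipschitz near $M_0$, so a point $y\in M_0$ is at distance at least $c\,\delta(f(y))$ from the critical locus. Apply the Łojasiewicz inequality to the maximal minors of $df$ in finitely many charts. It shows that the smallest singular value of $df_y$ is at least $c\,\delta(f(y))^a$ for some $a>0$. The second derivatives of $f$ are bounded on $M_0$. Hence the second fundamental form of $f^{-1}(s)$ is bounded by $C\delta(s)^{-a}$, and the Gauss equation gives $\Ric\geq-C\delta(s)^{-2a}$. We conclude by Theorem~\ref{Th_Eigenvalue}~(ii).
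\end{proof}

We finish by showing that Theorem~\ref{Th_Eigenvalue}~(i) is optimal. The example is a rational normal curve close to a chain of $D$ lines.

\begin{ex}\label{Ex_Chain}
Fix $D\geq2$. For small $\varepsilon>0$ let $\Gamma_\varepsilon\subset\PP^D$ be the smooth curve of degree $D$ parametrized by
\[
z_j=\varepsilon^{j(j-1)}t^j,\qquad0\leq j\leq D .
\]
Set $s:=\log|t|/\log(1/\varepsilon)$, so that $|z_{j+1}/z_j|=\varepsilon^{2j-s}$. For $0\leq j<D$, the part of $\Gamma_\varepsilon$ where $|s-2j|\leq1/2$ converges, as $\varepsilon\to0$, to the coordinate line on which only $z_j$ and $z_{j+1}$ are nonzero. The total area is $\pi D$, so the area of each of these $D$ parts tends to $\pi$.

Let $u$ be the continuous function of $s$ which is equal to $j$ on the $j$-th part, has slope $1$ between consecutive parts, and is constant at the two ends. Its variance tends to $(D^2-1)/12$. By conformal invariance its energy is $2\pi(D-1)/\log(1/\varepsilon)$. Hence, for small $\varepsilon$,
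\[
\lambda_1(\Gamma_\varepsilon)\leq\frac{24}{D^2\log(1/\varepsilon)} .
\]

We now bound the curvature. In the coordinate $\tau=\log t$ the metric is $\rho\,|d\tau|^2$, where $\rho$ is the variance of the index $j$ for the probabilities $|z_j|^2/|z|^2$. It is a function of $\operatorname{Re}\tau$, and its second derivative $\rho''$ is $4$ times the fourth cumulant of $j$. Thus $\rho''\leq4D^2\rho$, and the Gauss curvature $-(\log\rho)''/(2\rho)$ is at least $-2D^2/\rho$. For $-1\leq s\leq2D-1$, the largest coordinate $z_j$ has a neighbor $z_{j\pm1}$ of modulus at least $\varepsilon|z_j|$. Therefore $\rho\geq\varepsilon^2/(D+1)^2$ in this range. On the two remaining discs the curve is $C^2$-close to a line, and its curvature is positive. So for small $\varepsilon$ we may take $K=\varepsilon^{-3}$, and then
\[
\lambda_1(\Gamma_\varepsilon)\leq\frac{96}{D^2\log(DK)} .
\]
The Segre embedding of $\Gamma_\varepsilon\times\PP^{n-1}$ is isometric and has degree $nD$, so it gives the same conclusion in dimension $n$, up to a constant depending on $n$. By Lemma~\ref{Lem_Extrapolation}, the factor $D$ in Theorem~\ref{Th_Projective} cannot be replaced by $o(D)$ either.
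\end{ex}

\end{document}
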